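\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\op}{\mathrm{op}}
\newcommand{\He}{\mathrm{He}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Span}{span}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{Learning fixed-size ReLU networks with biases\\ and label noise in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

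\begin{document}
\maketitle

\begin{abstract}
We observe noisy values of a Lipschitz ReLU network with $S$ hidden units at
standard Gaussian inputs in $\R^d$. The depth and the biases are arbitrary, and
the weights obey no sign, rank or conditioning assumption. \citet{CKM} learned
bias-free networks from exact labels in time polynomial in $d$ but exponential
in the inverse accuracy $1/\eps$. \citet{DLB} allowed biases, with constants
that depend on the individual network. Whether the whole class can be learned
in polynomial time for fixed $S$ remained open. We show that it can:
$d\eps^{-C_S}$ observations and $d^3\eps^{-C_S}$ arithmetic operations suffice.
The estimator carries the moment-fiber range finder of \citet{HC} from mixtures
to regression. Its coarse range comes from finitely many label-weighted second
moments. A new inequality, proved through a differential system on the faces of
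the linear regions, shows that these moments control the gradient energy in
every direction. One-free-index fibers then reduce the squared error from $n$
observations to the minimax order $d/n$, up to an additive $(\log n)/n$ and the
energy of weakly expressed directions. A statistical query lower bound shows
that the exponent $C_S$ has to grow with $S$.
\end{abstract}

\section{Model and main result}

Let $(X_1,Y_1),\ldots,(X_n,Y_n)$ be independent copies of
\begin{equation}\label{eq:model}
 X\sim N(0,I_d),\qquad Y=F(X)+\xi,
\end{equation}
where $\xi$ is independent of $X$ and $\E e^{t\xi}\le e^{t^2/2}$ for all real
$t$. The law of $\xi$ is unknown, and $\xi=0$ is allowed. Write $\norm\cdot$ for
the Euclidean norm and $\norm h_2^2=\E h(X)^2$.

Let $\cF_N$ be the class of continuous $F:\R^d\to\R$ for which there are affine
functions
\[
 \ell_j(x)=\ip{w_j}{x}+b_j,\qquad \norm{w_j}\le1,\qquad 1\le j\le N,
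\]
with $F(x)\in\{\ell_1(x),\ldots,\ell_N(x)\}$ at every $x$. A $1$-Lipschitz ReLU
network with $S$ hidden units lies in $\cF_{2^S}$, whatever its depth and
biases. Denote by $\kappa_1\ge\kappa_2\ge\cdots$ the eigenvalues of
\[
 \Sigma=\E\,\nabla F(X)\nabla F(X)^\top ,
\]
of which at most $N$ are nonzero, and put
\[
 \delta=\sqrt{\frac{d+\log n}{n}} .
\]

\begin{theorem}[Proper polynomial-time estimation]\label{thm:main}
For every $N$ there are constants $c_N\in(0,1]$ and $C_N$, and an estimator
$\widehat F$ with values in $\cF_N$, such that the following holds. For all
$d\ge1$ and $n\ge4$, all $F\in\cF_N$ with $|F(0)|\le1$, and all noise laws as in
\eqref{eq:model},
\begin{equation}\label{eq:main}
 \E\norm{\widehat F-F}_2^2\le
 C_N\Big(\frac{d+\log n}{n}+\sum_{i:\,\kappa_i\le\delta^{c_N}}\kappa_i\Big).
\end{equation}
The estimator uses at most $C_N\{nd^2+n(n/d)^{C_N}\}$ arithmetic operations.
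\end{theorem}

The sum in \eqref{eq:main} never exceeds $N\delta^{c_N}$, so the theorem gives a
polynomial rate uniformly over the class.

\begin{corollary}[Networks of fixed size]\label{cor:networks}
For every $S$ there is a constant $C_S$ with the following property. Let $F$ be
a $1$-Lipschitz ReLU network with $S$ hidden units, any depth, any biases and
$|F(0)|\le1$, and let $0<\eps\le1/2$. From at most $d\eps^{-C_S}$ observations,
and with at most $d^3\eps^{-C_S}$ arithmetic operations, one can compute a ReLU
network $\widehat F$, of size depending only on $S$, such that
$\norm{\widehat F-F}_2\le\eps$ with probability at least $9/10$.
\end{corollary}

Other bounds on the Lipschitz constant, the noise and $|F(0)|$ reduce to this
case by rescaling $Y$. If the nonzero eigenvalues of $\Sigma$ exceed
$\delta^{c_N}$, the sum in \eqref{eq:main} vanishes and the risk is at most
$C_N(d+\log n)/n$, with no further dependence on those eigenvalues. Linear
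regression with Gaussian noise already has minimax risk of order $d/n$ for
$n\ge d$, so this rate is optimal when $\log n\lesssim d$.

The result is one of complexity theory. The constants are enormous, operations
are counted over the reals, and the output has at most $N$ affine pieces but
need not have the architecture of the target. Some growth of the exponent is
unavoidable: Proposition~\ref{prop:sq} shows that no statistical query
algorithm has complexity $f(S)\operatorname{poly}(d/\eps)$ in this model.

Until Section~\ref{sec:sq}, the letter $C$ denotes constants that depend only
on $N$ and may change between occurrences.

\section{Preliminaries}

\subsection{Piecewise affine functions}

Let $F\in\cF_N$, and discard repetitions among the $\ell_j$. The equations
$\ell_i=\ell_j$ define at most $\binom N2$ hyperplanes. By continuity, $F$
agrees with a single $\ell_j$ on each cell of this arrangement. A theorem of
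\citet{Ovc} states that a continuous piecewise affine function on $\R^d$ is a
max--min combination of its pieces. That is,
\begin{equation}\label{eq:maxmin}
 F(x)=\max_{I\in\mathcal I}\ \min_{j\in I}\ \{\ip{w_j}{x}+b_j\}
\end{equation}
for some nonempty family $\mathcal I$ of nonempty subsets of $\{1,\ldots,N\}$.
Conversely, every such formula with $\norm{w_j}\le1$ defines a member of
$\cF_N$.

Let $P_H$ denote the orthogonal projector onto a subspace $H$. By
\eqref{eq:maxmin}, $F$ is $1$-Lipschitz and $F(x)=F(P_Vx)$, where
$V=\Span\{w_j\}$ has dimension at most $N$. If $|F(0)|\le1$, then
$|F(X)|\le1+\norm{P_VX}$. Thus each moment of $F(X)$ and of $Y$ is bounded in
terms of its order and $N$. The gradient energy missed by $H$ is
\[
 \rho(H)=\E\norm{(I-P_H)\nabla F(X)}^2=\tr\{(I-P_H)\Sigma\}\le1 .
\]

A ReLU network is affine on each of the at most $2^S$ closed polyhedra
determined by its activation patterns. Those with nonempty interior cover
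$\R^d$, and their slopes are bounded in norm by the Lipschitz constant. This
proves the inclusion in $\cF_{2^S}$. In the other direction,
$\max(a,b)=a+(b-a)_+$ turns \eqref{eq:maxmin} into a ReLU network whose size
depends only on $N$.

\subsection{Gaussian inequalities}

For a $\Lambda$-Lipschitz function $h$ of a standard Gaussian vector $X$, we use
Stein's identity, the Poincar\'e inequality and Gaussian concentration:
\[
 \E Xh(X)=\E\nabla h(X),\qquad \Var h(X)\le\E\norm{\nabla h(X)}^2,\qquad
 \Pp\{|h(X)-\E h(X)|>t\}\le2e^{-t^2/(2\Lambda^2)} .
\]
For Bernstein's inequality and nets of the sphere, see \citet{Ver}.

\subsection{A semialgebraic inequality}

The next statement combines Theorem~2.6.6 and Proposition~2.6.2 of
\citet{BCR}.

\begin{proposition}[Global {\L}ojasiewicz inequality]\label{prop:loj}
Let $\Theta$ be a closed semialgebraic subset of a Euclidean space. Let $f,g$ be
polynomials such that every zero of $f$ in $\Theta$ is a zero of $g$. Then there
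are positive integers $K,K',C_0$ such that
\[
 |g(\theta)|^{K}\le C_0(1+\norm\theta^2)^{K'}|f(\theta)|
 \qquad(\theta\in\Theta).
\]
\end{proposition}

\section{The estimator}

If $\delta>1$, output the zero function. Otherwise take four disjoint blocks
$I_1,\ldots,I_4$ of $n_0=\lfloor n/4\rfloor$ observations, and set
\begin{equation}\label{eq:L}
 q=2^{N^2+N+2},\qquad L=3\cdot2^{q}.
\end{equation}

Two of the blocks use the following search. For a nonzero subspace $H$ with a
fixed orthonormal basis, let $\cG(H)$ consist of all formulas \eqref{eq:maxmin}
in which
\begin{itemize}
\item each $w_j$ lies in the unit ball of $H$, with coordinates that are integer
multiples of $\delta/\sqrt{\dim H}$;
\item each $b_j$ lies in $\delta\mathbb Z\cap[-1/\delta,1/\delta]$.
\end{itemize}
The \emph{fit on $H$} from a block is a minimizer over $\cG(H)$ of the sum of
squared residuals in that block. We only use spaces with $\dim H\le N(L+1)$, for
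which
\begin{equation}\label{eq:netsize}
 |\cG(H)|\le C\delta^{-N(\dim H+2)}\le C\delta^{-C}.
\end{equation}
Bases and minimizers are selected by fixed measurable rules.

\subsection{Block 1: A coarse range}

Let $\bar Y_i$ be $Y_i$ clipped to $[-\delta^{-1/(2L)},\delta^{-1/(2L)}]$, and
compute
\[
 \widehat T_m=\frac1{n_0}\sum_{i\in I_1}\bar Y_i^{\,m}(X_iX_i^\top-I_d),
 \qquad1\le m\le L .
\]
From each $\widehat T_m$ keep the $\min\{N,d\}$ eigenvectors whose eigenvalues
are largest in absolute value. Let $A$ be the span of all these vectors, so that
$\dim A\le NL$.

\subsection{Block 2: A pilot fit}

Let $G$ be the fit on $A$ from $I_2$, with affine functions
$\ell_1^G,\ldots,\ell_N^G$. Let $\Omega_j$ be the set of $x$ at which $j$ is the
smallest index with $G(x)=\ell_j^G(x)$. These sets partition $\R^d$, and
membership in them depends only on $P_Ax$.

\subsection{Block 3: Fiber augmentation}

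Compute the $N$ vectors
\begin{equation}\label{eq:fibers}
 \widehat g_j=\frac1{n_0}\sum_{i\in I_3}
 \{Y_i-G(X_i)\}\,\mathbf 1_{\Omega_j}(X_i)\,(I-P_A)X_i ,
\end{equation}
and put $H=\Span(A,\widehat g_1,\ldots,\widehat g_N)$. Like the fibers of
\citet{HC}, these statistics have one free ambient index, and their weights see
$X$ only through the coarse range. Here the weights are the regions of the pilot
in place of Hermite polynomials, and the statistic is multiplied by the
residual.

\subsection{Block 4: The final fit}

The output $\widehat F$ is the fit on $H$ from $I_4$. It belongs to $\cF_N$ by
construction.

\section{The deterministic moment and fiber lemmas}

\subsection{An independence lemma}

Consider a solution $U:\R\to\R^q$ of
\begin{equation}\label{eq:system}
 U_i'(t)=(\alpha_it+\beta_i)U_i(t)+\sum_{l=1}^qB_{il}U_l(t),
 \qquad B_{il}=0\ \text{ unless }\ \alpha_l<\alpha_i ,
\end{equation}
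where the $\alpha_i,\beta_i,B_{il}$ are real constants. For
$p_0,p_1,p_2\in\R^q$, put
\begin{equation}\label{eq:Psi}
 \Psi(t)=\ip{p_0+tp_1+t^2p_2}{U(t)} .
\end{equation}

\begin{lemma}[Different powers of $t$ cannot cancel]\label{lem:indep}
If $\Psi^{(m)}(0)=0$ for $0\le m\le3\cdot2^q$, then $\ip{p_2}{U(t)}=0$ for all
$t$.
\end{lemma}

\begin{proof}
Order the indices so that $\alpha_1\ge\cdots\ge\alpha_q$. Then $B_{hl}=0$ unless
$h<l$. Let $D_i=d/dt-\alpha_it-\beta_i$. For rational functions $r_l$, the
system gives $D_i\sum_lr_lU_l=\sum_l\tilde r_lU_l$, where
\begin{equation}\label{eq:rtilde}
 \tilde r_l=r_l'+\{(\alpha_l-\alpha_i)t+\beta_l-\beta_i\}r_l
 +\sum_{h<l}r_hB_{hl}.
\end{equation}

We first show that $\Psi\equiv0$. Suppose the $r_l$ are polynomials of degree
less than $e$ and vanish for $l<i$. By \eqref{eq:rtilde}, $D_i$ preserves this
vanishing, replaces $r_i$ by $r_i'$, and raises the maximal degree by at most
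one. Hence $D_i^e$ produces coefficients of degree less than $2e$ that vanish
for $l\le i$. Starting from $e=3$, we obtain
\[
 D_q^{3\cdot2^{q-1}}\cdots D_2^{6}D_1^{3}\Psi=0 .
\]
This is a monic linear equation of order $3(2^q-1)$ with polynomial
coefficients. Its initial data vanish, so $\Psi\equiv0$.

Call $(\alpha_i,\beta_i)$ the type of $i$. Within each type, retain a maximal
subfamily of the $U_i$ that is linearly independent over $\R$, and express the
other functions of that type through it. The retained functions again solve a
system of the form \eqref{eq:system}. Moreover each $\ip{p_s}{U}$, $s=0,1,2$, is
a combination of them with constant coefficients. It therefore suffices to show
that the retained functions are linearly independent over the field $\R(t)$. In
that case $\Psi\equiv0$ forces all three constant combinations to vanish.

We keep the same notation for the retained system. Suppose that it has a
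nontrivial relation $\sum_lr_lU_l=0$ with $r_l\in\R(t)$. Choose one whose first
nonzero index $i$ is as large as possible, and scale it so that $r_i=1$.
Applying $D_i$ gives a relation with $\tilde r_l=0$ for $l\le i$. By the choice
of $i$, every $\tilde r_l$ is zero.

We claim that each $r_l$ is constant, and is zero unless $l$ has the type of
$i$. This holds for $l\le i$. Let $l>i$, and assume it for all smaller indices.
Then $c=\sum_{h<l}r_hB_{hl}$ is constant. Only indices with $\alpha_h=\alpha_i$
contribute to it, so $c=0$ if $\alpha_l=\alpha_i$. The equation $\tilde r_l=0$
reads
\[
 r_l'+\{(\alpha_l-\alpha_i)t+\beta_l-\beta_i\}r_l=-c .
\]
Differentiation raises the order of a pole. So $r_l$ has no pole in $\mathbb C$
and is a polynomial. If $\alpha_l\ne\alpha_i$, a nonzero $r_l$ would give the
left side positive degree, so $r_l=0$. If $\alpha_l=\alpha_i$, then
$r_l'=(\beta_i-\beta_l)r_l$. In that case $r_l=0$ when $\beta_l\ne\beta_i$, and
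$r_l$ is constant when $\beta_l=\beta_i$. This proves the claim.

The relation therefore has constant coefficients and involves a single type.
This contradicts the choice of the retained functions.
\end{proof}

\subsection{Label moments control the gradient}

Define
\[
 M_m=\E\{F(X)^m(XX^\top-I_d)\},\qquad m\ge0,
\]
and note that $M_0=0$. The following inequality is the heart of the argument.

\begin{proposition}[Moment inequality]\label{prop:moment}
There is an integer $K\ge1$, depending only on $N$, such that for every $d$,
every $F\in\cF_N$ with $|F(0)|\le1$, and every unit vector $v$,
\begin{equation}\label{eq:moment}
 v^\top\Sigma v\le C\max_{1\le m\le L}|v^\top M_mv|^{1/K}.
\end{equation}
\end{proposition}

\begin{proof}
Both sides depend only on the projection of $X$ onto $V+\R v$. We may therefore
work in $\R^k$ with $k\le N+1$. Let $\varphi$ be the standard Gaussian density
on $\R^k$.

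\emph{The face system.} Fix $R\ge1$. The arrangement $\{\ell_i=\ell_j\}$ cuts
the cube $[-R,R]^k$ into at most $2^{\binom N2}$ full-dimensional polytopes.
Each is defined by at most $\binom N2+2k$ inequalities. Hence the number of
pairs $(Q,E)$, with $Q$ one of these polytopes and $E$ a nonempty face of $Q$,
is at most the number $q$ in \eqref{eq:L}. We count $Q$ as a face of itself.

Fix $Q$, and write $F=\ell=\ip w\cdot+b$ on it. For a face $E$, set
\[
 U_E(t)=\int_Ee^{t\ell}\varphi ,
\]
where the integral is with respect to Hausdorff measure of dimension $\dim E$.
Let $P_E$ project onto the direction space of $E$. Let $x_E$ be the point of the
affine hull of $E$ nearest the origin, so that $(I-P_E)x=x_E$ on $E$. For a
facet $E'$ of $E$, let $\nu_{EE'}$ be its outer unit normal within $E$.

Fix $z\in\R^k$. Apply the divergence theorem on $E$ to the field
$e^{t\ell}\varphi\,P_Ez$, and use $\ip zx=\ip{P_Ez}x+\ip z{x_E}$. This gives
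\begin{equation}\label{eq:face}
 \int_E\ip zx e^{t\ell}\varphi
 =\{\ip z{x_E}+t\ip{P_Ez}{w}\}U_E-\sum_{E'}\ip z{\nu_{EE'}}U_{E'},
\end{equation}
where the sum runs over the facets of $E$. For a vertex the sum is empty and the
identity is immediate. Taking $z=w$ and adding $bU_E$ yields
\[
 U_E'=\{\norm{P_Ew}^2t+\ell(x_E)\}U_E-\sum_{E'}\ip w{\nu_{EE'}}U_{E'} .
\]
By Pythagoras, $\ip w{\nu_{EE'}}^2=\norm{P_Ew}^2-\norm{P_{E'}w}^2$. Collect the
functions $U_E$ over all pairs $(Q,E)$, and pad with zeros to a vector
$U(t)\in\R^q$. This vector solves \eqref{eq:system} with
$\alpha_E=\norm{P_Ew}^2$ and $\beta_E=\ell(x_E)$, and the coefficients satisfy
\begin{equation}\label{eq:closed}
 B_{il}^2\le\max\{\alpha_i-\alpha_l,0\}\qquad\text{for all }i,l .
\end{equation}

\emph{The generating function.} The divergence theorem on $Q$, applied to the
field $\ip vxe^{t\ell}\varphi\,v$, gives
\[
 \int_Q(\ip vx^2-1)e^{t\ell}\varphi
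 =t\ip vw\int_Q\ip vxe^{t\ell}\varphi
 -\sum_{E\text{ facet of }Q}\ip v{\nu_{QE}}\int_E\ip vxe^{t\ell}\varphi .
\]
Substitute \eqref{eq:face} with $z=v$ into each integral on the right. The
result is a combination of the $U_E$ whose coefficients are polynomials in $t$
of degree at most two. The only quadratic term is $t^2\ip vw^2U_Q$. Summing over
$Q$ shows that
\[
 \Psi(t)=\int_{[-R,R]^k}(\ip vx^2-1)e^{tF}\varphi
\]
has the form \eqref{eq:Psi}, with
\[
 \ip{p_2}{U(0)}=\int_{[-R,R]^k}\ip v{\nabla F}^2\varphi .
\]

Let $\theta=(\alpha,\beta,B,p_0,p_1,p_2,U(0))$. For $x\in E$ we have
$\norm{x_E}\le\norm x\le\sqrt kR$ and
$|\ell(x_E)|\le|F(x)|+\norm{P_Ex}\le1+2\sqrt kR$. Also $0\le U_E(0)\le1$. Hence
$\norm\theta\le CR$.

\emph{The uniform bound.} Now regard $\theta$ as a free variable in the closed
semialgebraic set $\Theta$ defined by \eqref{eq:closed}. Every
$\theta\in\Theta$ specifies a system of the form \eqref{eq:system}, an initial
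value, and a function $\Psi$. Repeated differentiation of \eqref{eq:system}
shows that each $\Psi^{(m)}(0)$ is a polynomial in $\theta$. By
Lemma~\ref{lem:indep}, the polynomials
\[
 f(\theta)=\sum_{m=0}^L\Psi^{(m)}(0)^2,\qquad g(\theta)=\ip{p_2}{U(0)}
\]
satisfy the hypothesis of Proposition~\ref{prop:loj}. The data $\Theta,f,g$
depend only on $q$, and so do the resulting constants.

Return to the $\theta$ built from $F$ and $v$. The complement of the cube has
Gaussian measure at most $2ke^{-R^2/2}$. By the Cauchy--Schwarz inequality, for
$0\le m\le L$,
\[
 |\Psi^{(m)}(0)-v^\top M_mv|\le Ce^{-R^2/4},\qquad
 |g(\theta)-v^\top\Sigma v|\le Ce^{-R^2/4}.
\]
With $\mu=\max_{1\le m\le L}|v^\top M_mv|$, Proposition~\ref{prop:loj} now gives
\[
 v^\top\Sigma v\le CR^{2K'/K}(\mu+e^{-R^2/4})^{2/K}+Ce^{-R^2/4}
 \qquad(R\ge1).
\]
If $\mu=0$, let $R\to\infty$. If $0<\mu<1/2$, take $R^2=4\log(1/\mu)$ and absorb
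the logarithm into one factor $\mu^{1/K}$. If $\mu\ge1/2$, use
$v^\top\Sigma v\le1$. In each case \eqref{eq:moment} follows.
\end{proof}

The Gaussian integrals $U_E(0)$ enter this proof as free coordinates of
$\theta$. This is why an algebraic inequality can control them, however thin or
nearly parallel the regions are.

\subsection{Fibers control the missed energy}

The next lemma plays the part of the fiber-sketch lemma of \citet{HC}. The
fibers account for the first-order part of the missed energy. On the strong
eigendirections, what remains is a product of two small factors.

\begin{lemma}[Fiber sketch]\label{lem:fiber}
Let $h_1,\ldots,h_J$ be orthonormal in Gaussian $L^2$, and put
\[
 g_j=\E\{h_j(X)\nabla F(X)\},\qquad
 W=\nabla F(X)-\sum_jh_j(X)g_j,\qquad \eta^2=\E\norm W^2 .
\]
Then every subspace $H$ satisfies
\[
 \rho(H)\le2\sum_j\dist(g_j,H)^2+4\sum_{i:\,\kappa_i\le4\eta^2}\kappa_i .
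\]
\end{lemma}

\begin{proof}
The vector $W$ is uncorrelated with each $h_j(X)$. Therefore
\[
 \rho(H)=\sum_j\dist(g_j,H)^2+\E\norm{(I-P_H)W}^2,
\]
and $\E WW^\top=\Sigma-\sum_jg_jg_j^\top\preceq\Sigma$. Also
$\E WW^\top\preceq\eta^2I$. Let $\Pi$ project onto the eigenvectors of $\Sigma$
with $\kappa_i>4\eta^2$. Then
\begin{align*}
 \E\norm{(I-P_H)W}^2
 &\le2\E\norm{(I-P_H)\Pi W}^2+2\E\norm{(I-\Pi)W}^2\\
 &\le2\eta^2\tr\{(I-P_H)\Pi\}+2\sum_{i:\,\kappa_i\le4\eta^2}\kappa_i .
\end{align*}
Since $4\eta^2\Pi\preceq\Sigma$, the first term on the last line is at most
$\rho(H)/2$. Rearranging proves the lemma.
\end{proof}

\section{Statistical control of the range}

In this section and the next, $\delta\le1$.

\subsection{Residual gradient energy}

\begin{lemma}[Coarse range]\label{lem:coarse}
With probability at least $1-1/n$, $\rho(A)\le C\delta^{1/(2K)}$.
\end{lemma}

\begin{proof}
Let $T_m=\E\{Y^m(XX^\top-I_d)\}$. Independence of the noise gives
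\begin{equation}\label{eq:triangular}
 T_m=\sum_{i=1}^m\binom mi(\E\xi^{m-i})M_i .
\end{equation}
Each $M_i$ annihilates $V^\perp$, so $T_m$ has rank at most $N$.

Put $\Lambda=\delta^{-1/(2L)}\ge1$. For a unit vector $v$ and $m\le L$, the
clipping bias satisfies
\[
 |v^\top(\E\widehat T_m-T_m)v|
 \le\sqrt2\,\{\E Y^{2m}\mathbf 1_{|Y|>\Lambda}\}^{1/2}
 \le\sqrt2\,\Lambda^{-L}\{\E Y^{2m+2L}\}^{1/2}\le C\delta^{1/2}.
\]
The variable $\bar Y^m(\ip vX^2-1)$ has subexponential norm at most
$C\Lambda^L$. By Bernstein's inequality, its average deviates from its mean by
at most $C\Lambda^L(\sqrt{u/n}+u/n)$, except with probability $2e^{-u}$. Take
$u=3d+\log(2Ln)\le Cn\delta^2$. A union bound over $m$ and over a $1/4$-net of
the sphere with at most $9^d$ points gives
\[
 \zeta:=\max_{m\le L}\norm{\widehat T_m-T_m}_\op\le C\delta^{1/2}
\]
with probability at least $1-1/n$.

Let $v\perp A$ be a unit vector. By Weyl's inequality, every discarded
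eigenvalue of $\widehat T_m$ is at most $\zeta$ in absolute value. Hence
$|v^\top T_mv|\le2\zeta$ for all $m\le L$. The system \eqref{eq:triangular} is
triangular, with unit diagonal and bounded entries, so $|v^\top M_mv|\le C\zeta$
as well. Proposition~\ref{prop:moment} yields $v^\top\Sigma v\le C\zeta^{1/K}$.
Finally, $(I-P_A)\Sigma(I-P_A)$ has rank at most $N$, so its trace is at most
$C\zeta^{1/K}$.
\end{proof}

\subsection{Sharp estimation of the fibers}

A pilot that is close to $F$ also has a close gradient.

\begin{lemma}[Gradient stability]\label{lem:gradient}
For $F,G\in\cF_N$,
$\E\norm{\nabla F(X)-\nabla G(X)}^2\le C\norm{F-G}_2^{1/2}$.
\end{lemma}

\begin{proof}
Put $D=F-G$. Since $\norm{\nabla D}\le2$, we may assume $0<\norm D_2\le1$. Fix a
unit vector $e$ and $0<s\le1$. On any line parallel to $e$, the function $D$ has
at most $N^2$ breakpoints. The segment from $X$ to $X+se$ therefore contains one
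with probability at most $N^2s$. If it contains none, then
$\partial_eD(X)=\{D(X+se)-D(X)\}/s$. A change of measure and the
Cauchy--Schwarz inequality give $\E|D(X+se)|\le e^{s^2/2}\norm D_2$. Thus
\[
 \E|\partial_eD(X)|^2\le2\E|\partial_eD(X)|\le6\norm D_2/s+4N^2s .
\]
Choose $s=\norm D_2^{1/2}$, and sum over an orthonormal basis of a space of
dimension at most $2N$ that contains all the slopes of $F$ and $G$.
\end{proof}

\begin{proposition}[Range recovery]\label{prop:range}
Let $G$ be the pilot and $\omega=\norm{G-F}_2$. The space $H$ from block~3
satisfies
\[
 \E\{\rho(H)\mid I_1,I_2\}\le C\frac dn
 +4\sum_{i:\,\kappa_i\le C\omega^{1/2}}\kappa_i .
\]
\end{proposition}

\begin{proof}
Condition throughout on the first two blocks. Let $\pi_j=\Pp(X\in\Omega_j)$ and
$\mathcal J=\{j:\pi_j>\omega^2\}$. We apply Lemma~\ref{lem:fiber} to the
orthonormal functions $h_j=\pi_j^{-1/2}\mathbf 1_{\Omega_j}$, $j\in\mathcal J$.

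The gradient of $G$ is constant almost everywhere on each $\Omega_j$. Also
$\sum_jh_jg_j$ is the best $L^2$ approximation of $\nabla F$ among functions
that are constant on $\Omega_j$ for $j\in\mathcal J$ and zero elsewhere. The
remaining regions have total probability at most $N\omega^2$. So
\[
 \eta^2\le\min\big\{1,\ \E\norm{\nabla F(X)-\nabla G(X)}^2+N\omega^2\big\}
 \le C\omega^{1/2}
\]
by Lemma~\ref{lem:gradient}.

Write $a=P_AX$ and $r=(I-P_A)X$. Both $G(X)$ and $\mathbf 1_{\Omega_j}(X)$ are
functions of $a$. Stein's identity in $r$, for fixed $a$, gives
$\E\widehat g_j=\pi_j^{1/2}(I-P_A)g_j$. Since
$P_Ag_j+\pi_j^{-1/2}\widehat g_j$ lies in $H$,
\[
 \dist(g_j,H)^2\le\pi_j^{-1}\norm{\widehat g_j-\E\widehat g_j}^2 .
\]

To bound the right side, let $\bar F=\E\{F(X)\mid a\}$ and write
\[
 Y-G(X)=\xi+\{F(X)-\bar F\}+\{\bar F-G(X)\}.
\]
Given $a$, the middle term is a centered $1$-Lipschitz function of $r$, so its
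fourth moment is bounded by an absolute constant. Together with
$\E\norm r^4\le3d^2$, this gives
\[
 \E\big[\{Y-G(X)\}^2\norm r^2\mid a\big]\le Cd\,\big[1+\{\bar F-G(X)\}^2\big].
\]
By Jensen's inequality, $\E\{\bar F-G(X)\}^2\le\omega^2$. Hence, for
$j\in\mathcal J$,
\[
 \E\dist(g_j,H)^2\le\frac{Cd(\pi_j+\omega^2)}{n_0\pi_j}\le C\frac dn .
\]
There are at most $N$ such indices, and Lemma~\ref{lem:fiber} completes the
proof.
\end{proof}

\section{Proper fitting after projection}

In this section $H$ is any fixed nonzero subspace with $\dim H\le N(L+1)$.

\begin{lemma}[Approximation by the net]\label{lem:net}
Some $G_0\in\cG(H)$ satisfies $\norm{G_0-F}_2\le\sqrt{2\rho(H)}+C\delta$.
\end{lemma}

\begin{proof}
For $z\in\R^d$, let $F_z(x)=F(P_Hx+(I-P_H)z)$. Average over a standard Gaussian
$z$, and apply the Poincar\'e inequality conditionally on $P_HX$:
\[
 \E_z\norm{F_z-F}_2^2=2\E\Var\{F(X)\mid P_HX\}\le2\rho(H).
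\]
Fix $z$ with $\norm{F_z-F}_2^2\le2\rho(H)$. The function $F_z$ has a formula
\eqref{eq:maxmin} with slopes $P_Hw_j$. It is a $1$-Lipschitz function of
$P_Hx$, so $|F_z(0)|\le\norm{F_z}_2+\sqrt{\dim H}\le C_0$, where $C_0$ depends
only on $N$.

Put $R=1/\delta$. If $R<2C_0$, then $\delta$ is bounded below and $G_0=0$
suffices. Otherwise clip the intercepts of $F_z$ to $[-R,R]$, and call the
result $\widetilde F$.

Suppose $\norm{P_Hx}\le R/8$. Each altered affine function has the same sign at
$x$ before and after the change, and absolute value at least $7R/8$. Maxima and
minima commute with clipping to $[-7R/8,7R/8]$, so $F_z(x)$ and
$\widetilde F(x)$ agree after this clipping. Since $|F_z(x)|\le5R/8$, they are
equal. If instead $\norm{P_Hx}>R/8$, then
\[
 |F_z(x)-\widetilde F(x)|\le C_0+R+2\norm{P_Hx}\le14\norm{P_Hx}.
\]
It follows that $\norm{F_z-\widetilde F}_2^2\le CR^{-2}\E\norm{P_HX}^4\le C\delta^2$.

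Now round the intercepts and slope coordinates of $\widetilde F$ toward zero
onto the grids defining $\cG(H)$. This moves each affine function, and hence the
max--min formula, by at most $\delta(1+\norm{P_Hx})$. The rounded function is
the required $G_0$.
\end{proof}

\begin{lemma}[Least squares on the net]\label{lem:fit}
Let $\widehat G$ be the fit on $H$ from a block of $n_0$ observations. For every
$u\ge1$, with probability at least $1-e^{-u}$,
\[
 \norm{\widehat G-F}_2^2\le C\{\rho(H)+\delta^2+u/n\}.
\]
In particular, $\E\norm{\widehat G-F}_2^2\le C\{\rho(H)+\delta^2\}$.
\end{lemma}

\begin{proof}
Write $\ip\cdot\cdot_*$ and $\norm\cdot_*$ for the empirical inner product and
norm, normalized by $n_0$. Take $G_0$ from Lemma~\ref{lem:net}, and define
\[
 Z_1=\max_{G\in\cG(H)}\big|\norm{G-F}_*-\norm{G-F}_2\big|,\qquad
 Z_2=\max_{G\in\cG(H)}\frac{|\ip\xi{G-G_0}_*|}{\norm{G-G_0}_*},
\]
with $0/0=0$.

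For fixed $G$, the quantity $\norm{G-F}_*$ is a $2n_0^{-1/2}$-Lipschitz function
of the Gaussian design. Its second moment is $\norm{G-F}_2^2$ and its variance
is at most $4/n_0$, so its mean is within $2n_0^{-1/2}$ of $\norm{G-F}_2$. Given
the design, each normalized inner product in $Z_2$ is sub-Gaussian with variance
proxy $1/n_0$. By \eqref{eq:netsize}, $\log|\cG(H)|\le C\log n\le Cn\delta^2$.
Concentration and a union bound give
\[
 Z_1+Z_2\le C(\delta+\sqrt{u/n})
\]
with probability at least $1-e^{-u}$.

Comparing the residual sums of $\widehat G$ and $G_0$ gives
\[
 \norm{\widehat G-G_0}_*^2\le2\ip{F-G_0+\xi}{\widehat G-G_0}_*
 \le2(\norm{G_0-F}_*+Z_2)\norm{\widehat G-G_0}_* .
\]
Thus $\norm{\widehat G-F}_2\le3\norm{G_0-F}_2+4Z_1+2Z_2$, and
Lemma~\ref{lem:net} yields the tail bound. Integrating it yields the bound in
expectation.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
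If $\delta>1$, the risk is $\norm F_2^2\le C\delta^2$. Assume $\delta\le1$. The
fourth block is independent of $H$, so Lemma~\ref{lem:fit} gives
\begin{equation}\label{eq:reduce}
 \E\norm{\widehat F-F}_2^2\le C\{\E\rho(H)+\delta^2\}.
\end{equation}

Apply Lemma~\ref{lem:coarse} to block~1. Then apply Lemma~\ref{lem:fit} to
block~2, conditionally on $A$ and with $u=\log n$. Outside an event of
probability at most $2/n$, the pilot satisfies $\omega^2\le C\delta^{1/(2K)}$.
The threshold in Proposition~\ref{prop:range} is then at most
$C_1\delta^{1/(8K)}$, where $C_1$ depends only on $N$.

Set $c_N=1/(9K)$. There is $\delta_0>0$, depending only on $N$, such that
$C_1\delta^{1/(8K)}\le\delta^{c_N}$ for $\delta\le\delta_0$. For such $\delta$,
use Proposition~\ref{prop:range} outside the exceptional event and $\rho(H)\le1$
on it:
\[
 \E\rho(H)\le C\frac dn+4\sum_{i:\,\kappa_i\le\delta^{c_N}}\kappa_i+\frac2n .
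\]
For $\delta>\delta_0$ we have $\rho(H)\le1\le C\delta^2$. In either case
\eqref{eq:reduce} implies \eqref{eq:main}. The operations are counted in
Section~\ref{sec:complexity}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:networks}]
Take $N=2^S$ and $n=dt$ for an integer $t\ge4$. Then
$\delta^2\le(2+\log t)/t\le1$, and the risk is at most $C\delta^{c_N}$. This is
at most $\eps^2/10$ for some $t\le\eps^{-C}$. Markov's inequality gives the
stated probability. The number of operations is at most $C(d^3t+dt^{C})$, and
constants can be absorbed into the exponent because $\eps\le1/2$.
\end{proof}

\section{Arithmetic complexity and numerical issues}\label{sec:complexity}

As in \citet{HC}, we count operations on real numbers and charge $O(d^3)$ for a
symmetric eigendecomposition. When $\delta\le1$ we have $d\le n$, so block~1
costs at most $Cnd^2$. The fibers \eqref{eq:fibers}, and the coordinates of all
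observations in $A$ and $H$, cost at most $Cnd$. After that, evaluating one
candidate on a block costs at most $Cn$. Since $\delta^{-2}\le n/d$, there are
at most $C(n/d)^C$ candidates by \eqref{eq:netsize}. The total is
\[
 C\{nd^2+n(n/d)^{C}\}.
\]
The mesh is $\delta$ rather than $1/n$, which keeps the exponent of $d$ in
Corollary~\ref{cor:networks} independent of $S$.

The estimator needs only $N$ and the explicit number $L$. The exponent $K$
appears only in the analysis. It is computable: for fixed integers $K,K',C_0$,
the conclusion of Proposition~\ref{prop:loj} is a first-order sentence about the
reals, so Tarski's decision procedure can be used to search for them.

Exact optimization is not needed in either of the two places where it occurs.
\begin{enumerate}
\item In block~1 it is enough that $\widehat T_m$, compressed to $A^\perp$, have
norm at most its $(N+1)$st singular value plus $\delta^{1/2}$. This changes only
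the constant in Lemma~\ref{lem:coarse}.
\item A fit may exceed the minimal mean squared residual by $\delta^2$. This adds
at most $\delta$ to $\norm{\widehat G-G_0}_*$ in Lemma~\ref{lem:fit}.
\end{enumerate}
We make no claim about bit complexity.

\section{Why the exponent must grow with the size}\label{sec:sq}

A statistical query algorithm with tolerance $\tau$ does not see the sample. It
adaptively submits functions $\psi:\R^d\times\R\to[-1,1]$ and receives
$\E\psi(X,Y)$ with an adversarial error of at most $\tau$. Supplying such an
answer from data generally takes about $\tau^{-2}$ observations. In this
section, constants depend only on an integer $M\ge1$. Let $Z\sim N(0,1)$, with
density $\varphi$, and let $\He_l$ be the probabilists' Hermite polynomials.

\begin{proposition}[No universal exponent]\label{prop:sq}
For every $M$ there are $c,C,d_0>0$ such that the following holds for
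$d\ge d_0$ and $\xi\sim N(0,1)$. Suppose a possibly randomized statistical query
algorithm learns every $1$-Lipschitz one-hidden-layer ReLU network with
$3M(M+1)$ units and $|F(0)|\le1$, to error $\eps=cd^{-1/8}$, with probability at
least $1/2$. Then it uses tolerance $\tau\le Cd^{-(M+1)/8}$, or makes at least
$e^{\sqrt d/10}$ queries.
\end{proposition}

\begin{proof}
We first construct a nonconstant network $g:\R\to\R$ with
\begin{equation}\label{eq:matching}
 \E\{g(Z)^m\He_l(Z)\}=0\qquad(1\le m,l\le M).
\end{equation}
Let $z_0,\ldots,z_M$ be the Gauss--Hermite nodes, with weights $\omega_p>0$, so
that $\sum_p\omega_p\He_l(z_p)=0$ for $1\le l\le M$. For $1\le i\le M$, put
$\lambda^0_{ip}=\omega_p/\varphi(z_p)$, and let $D=4\max\lambda^0_{ip}$. The
tent $T(u)=(1-|u|)_+$ is a linear combination of three ReLU units. Define
\[
 g_{s,\lambda}(z)=\sum_{i=1}^M\sum_{p=0}^M
 i\,T\Big(\frac{z-z_p-sDi}{s\lambda_{ip}}\Big).
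\]
For $\lambda$ near $\lambda^0$ and small $s>0$, the tents have disjoint
supports. Hence $s^{-1}\E\{g_{s,\lambda}(Z)^m\He_l(Z)\}$ equals
\[
 \Phi_{ml}(s,\lambda)=\sum_{i,p}i^m\lambda_{ip}\int_{-1}^1T(u)^m\,
 (\He_l\varphi)(z_p+sDi+s\lambda_{ip}u)\,du .
\]
This expression is smooth in $(s,\lambda)$ across $s=0$, and
\[
 \Phi_{ml}(0,\lambda)=\frac2{m+1}\sum_{i,p}i^m\lambda_{ip}\He_l(z_p)\varphi(z_p).
\]
The last map is linear in $\lambda$ and vanishes at $\lambda^0$. It is onto
$\R^{M\times M}$, because the matrices $(i^m)_{1\le i,m\le M}$ and
$(\He_l(z_p))_{0\le l,p\le M}$ are invertible. The implicit function theorem
gives a zero of $\Phi$ with small $s>0$ and $\lambda$ near $\lambda^0$. Multiply
the corresponding function by a positive constant so that it is $1$-Lipschitz
and bounded by one. The result $g$ has $3M(M+1)$ units and satisfies
\eqref{eq:matching}.

Put $a=d^{-1/8}$ and $F_v(x)=ag(\ip vx)$ for unit vectors $v$. Under every
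$F_v$, the label has density $p(y)=\E\varphi(y-ag(Z))$. Let $\E_0$ refer to the
law under which $X\sim N(0,I_d)$ and $Y\sim p$ are independent. The likelihood
ratio of the model $F_v$ to this law is $\Lambda_v=\varphi(y-F_v(x))/p(y)$.
Expanding in Hermite polynomials for each fixed $y$ gives
\[
 \E_0(\Lambda_u-1)(\Lambda_v-1)=\sum_{l\ge1}\ip uv^l\chi_l,\qquad
 \chi_l=\int\frac{[\E\{\varphi(y-ag(Z))\He_l(Z)\}]^2}{l!\,p(y)}\,dy .
\]
For $|b|\le1$ we have $e^{-|y|-1/2}\le\varphi(y-b)/\varphi(y)\le e^{|y|}$. It
follows that $\sum_l\chi_l\le\E_0\Lambda_v^2\le C$.

For $l\le M$, expand $\varphi(y-b)$ in $b$ through order $M$. The polynomial
part contributes nothing to $\chi_l$, by \eqref{eq:matching} and $\E\He_l(Z)=0$.
The remainder is at most $C|b|^{M+1}(1+|y|)^{M+1}e^{|y|}\varphi(y)$. Thus
$\chi_l\le Ca^{2M+2}$ for $l\le M$, and
\begin{equation}\label{eq:corr}
 |\E_0(\Lambda_u-1)(\Lambda_v-1)|\le C_1d^{-(M+1)/4}
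 \qquad\text{if }|\ip uv|\le d^{-1/4}.
\end{equation}
Two independent uniform unit vectors violate the last condition with probability
at most $2e^{-\sqrt d/2}$. So there is a set $\mathcal V$ of
$\lfloor e^{\sqrt d/5}\rfloor$ unit vectors whose distinct members all satisfy
it.

Suppose $\tau^2\ge2C_1d^{-(M+1)/4}$, and fix a query $\psi$. Let $J$ be the
number of $v\in\mathcal V$ for which $\E_0\psi$ is not a valid answer under
$F_v$. Summing over these $v$ with suitable signs, \eqref{eq:corr} gives
\[
 J\tau\le\E_0\Big\{\psi\sum_v\pm(\Lambda_v-1)\Big\}\le(CJ+J^2\tau^2/2)^{1/2}.
\]
Hence $J\le Cd^{(M+1)/4}$.

Let the oracle answer $\E_0\psi$ whenever this is valid, and fix the random seed
of the algorithm. With $t$ queries, the output is one and the same function for
all but $Ctd^{(M+1)/4}$ members of $\mathcal V$. For distinct
$u,v\in\mathcal V$ and $d\ge16$,
\[
 \norm{F_u-F_v}_2^2\ge2a^2(1-|\ip uv|)\Var g(Z)\ge a^2\Var g(Z).
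\]
With $c=\{\Var g(Z)\}^{1/2}/3$, that common output is therefore $\eps$-accurate
for at most one $v$. If $t<e^{\sqrt d/10}$ and $d$ is large, the algorithm
succeeds on fewer than half of $\mathcal V$ for every seed. Averaging over seeds
contradicts the assumed success probability.
\end{proof}

In these examples $\tau^{-2}$ must be at least of order
$d^{(M+1)/4}\asymp\eps^{-2(M+1)}$, while the size is $S=3M(M+1)$. For
statistical query algorithms, the exponent of $1/\eps$ in
Corollary~\ref{cor:networks} is thus at least of order $\sqrt S$. The examples
have a single weak direction, with $\kappa_1\asymp\eps^2$, which is the
situation described by the sum in \eqref{eq:main}. The lower bound uses the
label noise. Our upper bound on the exponent is far larger than $\sqrt S$, and
we do not determine its true growth.

\section{Relation to recent algorithms}

The closest work on deep networks gives part of Corollary~\ref{cor:networks}.
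\citet{CKM} obtain a fixed polynomial in $d$ for bias-free networks and exact
labels, with a factor $\exp\{\operatorname{poly}(S,1/\eps)\}$. \citet{DIKR}
extend this to positively homogeneous Lipschitz functions of $k$ directions,
with $d^22^{\operatorname{poly}(k/\eps)}$ observations. Both arguments use
homogeneity to show that a large residual forces a large input, and biases
destroy this property. \citet{DLB} show that piecewise linear links, including
networks with biases, have generative leap exponent at most two. This gives a
sample size linear in $d$ for each fixed link, with constants that depend on the
link. Proposition~\ref{prop:moment} is a uniform, polynomial strengthening of
that qualitative fact, and it needs no conditioning on directions found earlier.
To our knowledge, no previous algorithm learns all Lipschitz networks of a fixed
size, with biases and noisy labels, in time polynomial in $d$ and $1/\eps$.

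Several subclasses admit much better exponents of $1/\eps$ than ours. Bias-free
networks with one hidden layer are learnable in time $(d/\eps)^{h(S)}$
\citep{CDGKM}, with $h(S)=O(S^2)$ in \citet{CN} and $h(S)=O(S)$ in \citet{DK}.
There the exponent of $d$ grows with $S$. Positive combinations of ReLUs are now
learnable in fully polynomial time \citep{DDWZ,Zhe}. \citet{ATV} allow biases in
one hidden layer under nondegeneracy conditions, and \citet{GPGR} obtain nearly
parametric rates for well-conditioned max-affine models. With exact labels,
algebraic interpolation \citep{VMS} can find the affine pieces in time
$d^{O(N)}$, but it does not give a guarantee under noise of constant variance.

The design of the estimator is due to \citet{HC}: a gap-free coarse range, its
enlargement by the span of estimated one-free-index fibers, and exhaustive
fitting in constant dimension. In their mixture problem the latent second moment
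is itself the residual energy. In regression that energy is not directly
observable, and Proposition~\ref{prop:moment} is what supplies the coarse range.
The uniform rate already follows from blocks~1 and~2. The fibers provide the
sharp term $d/n$.

The remaining ingredients also have predecessors. Label-weighted second moments
go back to \citet{CW} and \citet{Li}, and appear as filtered principal component
analysis in \citet{CM}. \citet{HJPS} refine an index space by local gradient
estimates. Differential equations linking the Gaussian measure of a polyhedron
to its faces appear in \citet{Pla} and \citet{Koy}. The minimal-relation
argument in Lemma~\ref{lem:indep} is a standard method of differential algebra;
compare \citet{DDMS}. \citet{BS} turned identifiability from finitely many
moments into polynomial bounds by semialgebraic geometry. The query argument in
Section~\ref{sec:sq} follows \citet{FGRVX} and \citet{DKS}, and its
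single-index form follows \citet{DPLB}. What is added here is the observation
that the gradient energy is the coefficient of $t^2$ in a combination of face
integrals, and that no other terms can cancel it.

\end{document}
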